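\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Ergodicity on regular covers and harmonic functions]{On ergodicity of foliations on regular covers of half-translation surfaces and bounded harmonic functions}
\author{Claude}
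\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study directional flows on regular covers, with arbitrary deck group, of half-translation surfaces whose Lyapunov exponents vanish. For lattice surfaces, and for almost every surface in any orbit closure, almost every direction is ergodic if and only if the cover carries no non-constant bounded harmonic function. In general, boundary values of harmonic functions are first integrals, and locally they generate all the others. This gives ergodic covers with deck groups of intermediate and of exponential growth, and non-ergodic covers with amenable deck groups.
\end{abstract}

\section{Introduction}

\subsection{Group extensions of linear flows on the torus}
Let $G$ be a group generated by two elements $a$ and $b$. Draw the unit square grid in the plane and split every edge at its midpoint. A point moving along a straight line writes a word as follows. Crossing a horizontal edge upwards, it writes $a$ in the left half and $a^{-1}$ in the right half. Crossing a vertical edge to the right, it writes $b$ in the lower half and $b^{-1}$ in the upper half. Crossings in the opposite sense write the inverse letters. For every direction $\theta$ this defines a measure-preserving flow on $\T^2\times G$.

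For $G=\Z$, $a=1$, $b=0$ this is the deterministic random walk, which is ergodic in every irrational direction \cite{CK,Sc}. In general ergodicity forces $G$ to be amenable \cite{Zi}, and one may ask what the exact condition is.

The rule above is invariant under $x\mapsto-x$. It therefore defines a regular $G$-cover $Y$ of the sphere $\T^2/\pm$, punctured at the images of $(0,0)$, $(\frac12,0)$ and $(0,\frac12)$. A Riemann surface is called \emph{Liouville} if all its bounded harmonic functions are constant.

\begin{theorem}\label{thm:walk}
If $Y$ is Liouville, then the flow on $\T^2\times G$ is ergodic for a.e.\ $\theta$. Otherwise it is non-ergodic for a.e.\ $\theta$. The first case occurs for all nilpotent groups and, with the standard generators, for the lamplighter group $(\Z/2)\wr\Z$ and the groups $\langle a,b\mid aba^{-1}=b^n\rangle$, $n\ge2$.
\end{theorem}

Most work on infinite covers of flat surfaces concerns abelian deck groups. Ergodicity in a.e.\ direction was proved for classes of such covers by Hubert and Weiss \cite{HW} and by Ralston and Troubetzkoy \cite{RT}, and disproved for others by Fr\k{a}czek and Ulcigrai \cite{FU}. See \cite{ACRT} for recent results in self-similar directions. For surfaces built from graphs, including Cayley graphs, Hooper \cite{Ho} described the invariant measures by positive eigenfunctions on the graph, in a special set of directions of measure zero. We know of no earlier cover with a deck group of superpolynomial growth that is ergodic in a.e.\ direction.

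\subsection*{Ergodic planes and winding numbers}
In their study of Eaton lenses, Fr\k{a}czek and Schmoll \cite[Theorem~1.4]{FS} exhibited three half-translation tori $X_2,X_3,X_4$ whose universal covers $\widetilde X_k$ are ergodic in a.e.\ direction. Ergodicity survives when one also records how a leaf winds around each point of a lattice.

\begin{theorem}\label{thm:planes}
Let $k\in\{2,3,4\}$ and let $\Lambda\subset\widetilde X_k$ be the preimage of a singular point of $X_k$. On the maximal abelian cover of $\widetilde X_k\setminus\Lambda$ almost every directional foliation is ergodic.
\end{theorem}

Here the deck group over the punctured torus is the free metabelian group of rank two.

\subsection*{Reduction to quadratic differentials with constant complex structure}
Let $(X,q)$ be a compact connected half-translation surface of unit area and let $Z\subset X$ be a finite set. We call $(X,q,Z)$ \emph{isotrivial} if, for every $A\in\SL_2(\R)$, the affine map from $(X,q)$ to $A\cdot(X,q)$ is homotopic relative to $Z$ to a conformal map. There are two basic cases.
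\begin{itemize}
\item For $Z=\emptyset$, isotriviality means that all Lyapunov exponents of $(X,q)$ vanish (Lemma~\ref{lem:zero}).
\item If $X$ is a sphere and $|Z|\le3$, then every $q$ is isotrivial.
\end{itemize}
The group $\SL_2(\R)$ acts on the isotrivial differentials on $(X,Z)$, and every orbit closure carries an invariant probability measure of full support \cite{EMM}.

Let $Y$ be a connected regular cover of $X\setminus Z$ with deck group $G$. Denote by $\cF_\theta$ its foliation in direction $\theta$. It lifts to a translation flow $\varphi^\theta$ on the orientation double cover $\widehat Y$ of $Y$. If $\varphi^\theta$ is ergodic, then so is $\cF_\theta$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(X,q,Z)$ be isotrivial.
\begin{enumerate}
\item[(i)] If $Y$ is not Liouville, then $\cF_\theta$ is non-ergodic for a.e.\ $\theta$.
\item[(ii)] If $Y$ is Liouville, then $\varphi^\theta$ is ergodic for a.e.\ $\theta$ in each of the following cases:
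\begin{enumerate}
\item[(a)] $(X,q,Z)$ is a lattice surface;
\item[(b)] $q$ lies outside a $\nu$-null set, where $\nu$ is any given $\SL_2(\R)$-invariant probability measure on the isotrivial differentials;
\item[(c)] $G$ is virtually nilpotent.
\end{enumerate}
\end{enumerate}
\end{theorem}

In case (c) the cover is automatically Liouville. The closest earlier result is \cite[Theorem~1.5]{FS}, which is the case $Z=\emptyset$, $G=\Z^d$. All the surfaces constructed in \cite{FS} are lattice surfaces, so Theorem~\ref{thm:main} decides ergodicity for all their regular covers.

To every bounded harmonic function $h$ on $Y$ we attach a function $h^*(y,\theta)$ that is constant along $\cF_\theta$ and satisfies $h(y)=\frac1\pi\int_0^\pi h^*(y,\theta)\,d\theta$. These functions are the obstruction in (i). The next theorem, from which (a) and (b) follow, says that locally there is no other obstruction.

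\begin{theorem}\label{thm:complete}
For every regular cover $Y$ there is a countable family $\cH$ of bounded harmonic functions with the following property. In cases \textup{(a)} and \textup{(b)}, for a.e.\ $\theta$, every regular point of $\widehat Y$ has a neighbourhood on which each measurable $\varphi^\theta$-invariant function agrees a.e.\ with a measurable function of $(h^*(\cdot,\theta))_{h\in\cH}$.
\end{theorem}

Theorem~\ref{thm:main} is a flat counterpart of a theorem of Kaimanovich \cite{K3}: the horocycle flow on a regular cover of a closed hyperbolic surface is ergodic exactly when the cover is Liouville. Here the link with harmonic functions comes from Teichm\"uller theory. The affine deformations of $q$ form a holomorphic motion of the fixed surface $Y$, so under a Brownian deformation of $q$ every point of $Y$ performs a time-changed Brownian motion.

The rest of the proof adapts the entropy method of Kaimanovich--Vershik \cite{KV} and Derriennic \cite{De}; see \cite{KKR} for random environments. The relation between ergodic components of cocycles and boundaries of time-dependent random walks goes back to Connes and Woods \cite{CW}. Boundary values of holomorphic functions were used by Forni \cite{Fo} to construct invariant distributions on compact translation surfaces.

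\section{Ergodic and non-ergodic covers by pillowcase covers}

In this section we derive the applications from Theorem~\ref{thm:main}. We use the following known facts about a regular cover $Y$ of a Riemann surface $Y_0$ with deck group $G$.
\begin{enumerate}
\item[(L1)] If $Y_0$ is recurrent and $G$ is nilpotent, not necessarily finitely generated, then $Y$ is Liouville \cite{LS}. Closed surfaces and their $\Z$- and $\Z^2$-covers are recurrent, also after removal of a discrete set.
\item[(L2)] If $Y_0$ is closed and $G$ is polycyclic or has subexponential growth, then $Y$ is Liouville \cite{K1}.
\item[(L3)] If $Y_0$ is closed and $G=(\Z/2)\wr\Z^d$ with $d\ge3$, then $Y$ is not Liouville \cite{KV,Er}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
The pillowcase $\T^2/\pm$ with three of its corners as $Z$ is an isotrivial lattice surface. The flow on $\T^2\times G$ is the translation flow on $\widehat Y$. So the dichotomy follows from Theorem~\ref{thm:main}.

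Nilpotent groups are covered by (L1). In the other examples the map $a\mapsto1$, $b\mapsto0$ is a homomorphism onto $\Z$ with abelian kernel. The corresponding $\Z$-cover of the sphere is branched over only two of the punctures, so it is the plane minus a discrete set. Hence (L1) applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planes}]
By \cite{FS}, $X_k$ is a pillowcase cover with vanishing exponents. It is thus a lattice surface, and it is isotrivial relative to any one singular point, because translations of a torus are conformal. The cover in the statement is regular over the punctured torus, and it is Liouville by (L1).
\end{proof}

Let $X$ be a finite cover of the pillowcase branched over only three corners. Conformal maps of the sphere fixing these corners lift to $X$, so $X$ is a lattice surface with vanishing exponents; compare \cite{GH}. Its genus can be arbitrarily large. Hence every finitely generated group is the deck group of an unbranched cover of such a surface, and (L1)--(L3) give the following.

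\begin{corollary}
Let $Y$ be an unbranched regular $G$-cover of a lattice surface with vanishing exponents.
\begin{enumerate}
\item If $G$ is polycyclic or has subexponential growth, then a.e.\ directional foliation on $Y$ is ergodic.
\item If $G=(\Z/2)\wr\Z^d$, then a.e.\ directional foliation is ergodic for $d\le2$ and non-ergodic for $d\ge3$.
\end{enumerate}
\end{corollary}

\section{Quadratic differentials with constant complex structure}

\subsection{Isotrivial differentials}
The Lyapunov exponents of $(X,q)$ are those of the Kontsevich--Zorich cocycle on $H^1(X,\R)$, for the affine measure on the orbit closure.

\begin{lemma}\label{lem:zero}
The triple $(X,q,\emptyset)$ is isotrivial if and only if all Lyapunov exponents of $(X,q)$ vanish.
\end{lemma}

\begin{proof}
If the exponents vanish, then the Hodge norm on $H^1(X,\R)$ is constant along the $\SL_2(\R)$-orbit; see \cite[Theorem~3]{FMZ} and \cite[Theorem~4.7]{FS}. The Hodge norm and the intersection form determine the period matrix. By Torelli's theorem the period map has discrete fibres in Teichm\"uller space, so the marked complex structure is constant. Conversely, if the complex structure is constant, then so is the Hodge norm along all orbits in the orbit closure.
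\end{proof}

From now on $(X,q,Z)$ is isotrivial. By Teichm\"uller's uniqueness theorem $q$ has a pole outside $Z$. In particular $\widehat Y$ is connected.

We may assume that $X^\circ=X\setminus Z$ is hyperbolic. Indeed, on a sphere we add poles to $Z$ until it has three points, and on an unpunctured torus we add one pole. This preserves isotriviality, and removing a discrete set from $Y$ affects neither ergodicity nor bounded harmonic functions. We denote by $d$ the distance of curvature $-1$ on $Y$ and on the disc $\D$. The \emph{singular set} $\Sigma$ consists of $Z$ and the zeros and poles of $q$.

Let $\cQ$ be the space of isotrivial unit area differentials on $(X,Z)$ with the singularity type of $q$. For $q\in\cQ$ and $A\in\SL_2(\R)$ there are a unique $Aq\in\cQ$ and a unique homeomorphism
\[f_{A,q}\colon (X,q)\to(X,Aq)\]
that is affine with derivative $\pm A$ and homotopic to the identity relative to $Z$. It has a canonical lift $\tilde f_{A,q}$ to $Y$, which commutes with $G$. By uniqueness,
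\begin{equation}\label{eq:cocycle}
\tilde f_{A'A,q}=\tilde f_{A',Aq}\circ\tilde f_{A,q}.
\end{equation}
The quotient of $\cQ$ by the finite group $\operatorname{Aut}(X,Z)$ is a closed invariant subset of a stratum, so affine measures lift to $\cQ$. We put $g_t=\operatorname{diag}(e^t,e^{-t})$.

\subsection{The holomorphic motion}
Fix $q\in\cQ$. The map $f_{A,q}$ has Beltrami coefficient $z\bar q/|q|$ for some $z=z(A)\in\D$, and it depends only on $z$. We write $\tilde f_z$ for its lift. For
\[z(t,\theta)=-e^{2i\theta}\tanh t\]
it contracts the direction $\theta$ by the factor $e^{-t}$, and $d(0,z(t,\theta))=2t$. For $y\in Y$ put
\[F_y(z)=\tilde f_z(y).\]

\begin{lemma}\label{lem:motion}
The map $F_y\colon\D\to Y$ is holomorphic and $1$-Lipschitz. Moreover $F_y(0)=y$ and $F_{\gamma y}=\gamma F_y$ for $\gamma\in G$.
\end{lemma}

\begin{proof}
Uniformize $X^\circ$ by the upper half-plane. Lift the coefficient $z\bar q/|q|$ and extend it by zero to the lower half-plane. The normalized solution $w_z$ of the Beltrami equation depends holomorphically on $z$ \cite{AB}. By isotriviality the coefficient represents the base point of the Teichm\"uller space of $X^\circ$, so $w_z$ is the identity on the lower half-plane. Hence $w_z$ preserves the upper half-plane and commutes with the Fuchsian group, and it is the canonical lift of $f_z$. The Lipschitz bound is the Schwarz lemma.
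\end{proof}

\subsection{First integrals}
Let $h$ be a bounded harmonic function on $Y$. Then $h\circ F_y$ is bounded and harmonic on $\D$. By Fatou's theorem, for every $y$ and a.e.\ $\theta\in\R/\pi\Z$ the limit
\[h^*(y,\theta)=\lim_{t\to\infty}h\big(F_y(z(t,\theta))\big)\]
exists, also non-tangentially. Its mean over $\theta$ is $h(y)$.

\begin{lemma}\label{lem:integral}
For a.e.\ $\theta$, the function $h^*(\cdot,\theta)$ agrees a.e.\ with a function that is constant on the leaves of $\cF_\theta$.
\end{lemma}

\begin{proof}
Let $\tilde f=\tilde f_{z(t,\theta)}$, let $\partial_\theta$ be the unit derivative along $\cF_\theta$, and let $D$ be a fundamental domain for $G$. The map $\tilde f$ takes flat area to flat area and contracts the leaves by $e^{-t}$. Since the Dirichlet integral is conformally invariant,
\[\int_D|\partial_\theta(h\circ\tilde f)|^2\,|q|\le e^{-2t}\int_{\tilde f(D)}|\nabla h|^2\le Ce^{-2t}.\]
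The last step holds because the hyperbolic gradient of $h$ is bounded and $\tilde f(D)$ is again a fundamental domain. For a.e.\ $\theta$ the functions $h\circ\tilde f$ converge boundedly a.e.\ to $h^*(\cdot,\theta)$. So the distributional derivative of the limit along the leaves is zero.
\end{proof}

\subsection{Brownian motion}\label{sec:BM}
Let $(B_t)$ be the Brownian motion on $\D$ starting at $0$ and generated by the hyperbolic Laplacian. It converges to a boundary point $-e^{2i\Theta}$ with $\Theta$ uniformly distributed, and almost surely
\begin{equation}\label{eq:track}
d\big(B_{2t},z(t,\Theta)\big)=o(t).
\end{equation}
By conformal invariance and Lemma~\ref{lem:motion},
\begin{equation}\label{eq:timechange}
F_y(B_t)=W_{\tau(t)},\qquad \tau(t)=\int_0^t\|dF_y(B_s)\|^2\,ds\le t,
\end{equation}
where $W$ is a Brownian motion on $Y$ starting at $y$. If $\tau(\infty)<\infty$, we continue $W$ independently after that time. A bounded harmonic function on $\D$ has a.s.\ the same limit along $B$ as along the radius to its endpoint. Therefore, almost surely,
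\begin{equation}\label{eq:limits}
h^*(\gamma y,\Theta)=\lim_{t\to\infty}h(\gamma W_{\tau(t)})\qquad\text{for all }\gamma\in G.
\end{equation}

\section{Ergodicity of translation flows on infinite regular covers}

In this section we prove Theorem~\ref{thm:complete} and Theorem~\ref{thm:main}(ii). We fix the countable $G$-invariant family $\cH$ of Lemma~\ref{lem:BM} and put
\[\xi(y,\theta)=(h^*(y,\theta))_{h\in\cH}.\]
Replacing $y$ by $\gamma y$ permutes the coordinates of $\xi$. If $Y$ is Liouville, then $\xi$ is constant.

\subsection{Orbits of the Teichm\"uller maps}
Once $\xi$ is known, the position of a point after a long deformation is confined to a set of subexponential size.

\begin{lemma}\label{lem:small}
Let $\eps>0$. For large $n$ there are sets $K_n(\xi)\subset Y$, depending measurably on $\xi\in\R^{\cH}$, each a union of at most $e^{\eps n}$ balls of radius $\eps n$, such that for all $q\in\cQ$ and $y\in Y$
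\[\operatorname{Leb}\big\{\theta:F_y(z(n,\theta))\notin K_n(\xi(y,\theta))\big\}\to0 .\]
\end{lemma}

\begin{proof}
Take the sets of Lemma~\ref{lem:BM} for $\eps/2$. By \eqref{eq:timechange} we have $F_y(B_{2n})=W_s$ for some $s\le2n$.

If $\tau(\infty)=\infty$, then $\xi(y,\Theta)=\xi(W)$ by \eqref{eq:limits}. If $\tau(\infty)<\infty$, then $F_y(B_t)$ stays bounded, so it eventually lies in the ball centred at $o$ that belongs to all the sets. Hence $F_y(B_{2n})\in K_n(\xi(y,\Theta))$ with probability tending to $1$.

By \eqref{eq:track} and the Lipschitz bound, the distance from $F_y(z(n,\Theta))$ to $F_y(B_{2n})$ is $o(n)$. It remains to double the radii.
\end{proof}

\subsection{Representation by rectangles}
Fix an $\SL_2(\R)$-invariant probability measure $\nu$ on $\cQ$. We now study the vertical direction, and write $\xi=\xi_q$ for $\xi(\cdot,\pi/2)$. By rotation invariance, for $\nu$-a.e.\ $q$ this function is defined a.e., and $q$ has no horizontal or vertical saddle connection. In particular both foliations of $X$ are minimal.

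We choose one horizontal separatrix of $q$ uniformly at random. This replaces $(\cQ,\nu)$ by a finite extension on which $g_t$ still acts and preserves the measure. We keep the notation.

For $n\in\Z$ consider the open initial segment of length $e^{-n}$ of this separatrix. Follow each vertical separatrix until it first meets this segment. Let $I_n$ be the open initial segment that ends at the farthest of these points. Let $V_n$ be the union of the vertical separatrices, each followed until it first meets $I_n$. Then
\[I_{n+1}\subset I_n,\qquad V_n\subset V_{n+1},\]
and by minimality $V_n$ shrinks to $\Sigma$ as $n\to-\infty$. As in the usual construction of zippered rectangles, the complement of $\overline{I_n}\cup V_n$ consists of a bounded number of open rectangles of width at most $e^{-n}$.

We call the lifts of these rectangles to $\widehat Y$ \emph{rectangles of level $n$}. The deck group $\widehat G=G\times\Z/2$ of $\widehat Y$ over $X$ permutes them freely. Let $S_n(y)$ be the rectangle of level $n$ containing $y$. They have three properties.

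\smallskip
\noindent\textbf{(S)} By \eqref{eq:cocycle}, the lift of $\tilde f_{g_k,q}$ to the orientation covers takes the rectangles of level $n$ for $q$ to those of level $n-k$ for $g_kq$. It takes $\xi_q$ to $\xi_{g_kq}$.

\smallskip
\noindent\textbf{(M)} Inside a rectangle of level $n$, the variables $S_k$ with $k\le n$ depend a.e.\ only on the vertical coordinate. The variables $S_k$ with $k\ge n$, and all flow-invariant functions, depend a.e.\ only on the horizontal coordinate. Indeed, horizontal segments in the rectangle avoid $V_k$ for $k\le n$, and vertical ones avoid $I_k$ for $k\ge n$. So these two groups of variables are independent given $S_n$.

\smallskip
\noindent\textbf{(T)} Let $\phi$ be bounded and flow-invariant, and let $\phi_n(R)$ be its mean over a rectangle $R$ of level $n$. Then $\phi_n(S_n)\to\phi$ a.e. Indeed, the component of $S_0(y)\cap S_n(y)$ containing $y$ has the full height of $S_0(y)$ and the full width of $S_n(y)$. So the mean of $\phi$ over it is $\phi_n(S_n(y))$. These components form nested partitions of the horizontal coordinate of $S_0$ with mesh tending to zero, and the martingale theorem applies.

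\subsection{Entropy}
Choose measurably one rectangle of level $0$ in each $\widehat G$-orbit, and let $D_q$ be their union. Let $\PP$ be the law of $(q,y)$, where $q$ has law $\nu$ and $y$ is uniformly distributed in $D_q$. By (S), a $\widehat G$-invariant function of $(q,y)$, evaluated along the iterates of $(q,y)\mapsto(g_1q,\tilde f_{g_1,q}y)$, gives a stationary sequence. Consider the conditional Shannon entropies
\[H_n=H(S_n\mid q,S_0,\xi).\]

\begin{lemma}\label{lem:sublinear}
The numbers $H_n$ are finite, and $H_n=o(n)$.
\end{lemma}

\begin{proof}
Let $w_n$ be the width of $S_n$ in the metric of $q$. Since $S_0\cap S_n$ contains a strip of width $w_n$ and of the full height of $S_0$,
\[-\log\PP(S_n\mid q,S_0)\le L_n:=\log(w_0/w_n).\]
The sequence $\log(e^nw_n)$ is stationary, so $L_n/n\to1$ in probability. Also $L_n$ is a Birkhoff sum of the non-negative stationary sequence $\log(w_k/w_{k+1})$. By the ergodic theorem this sequence is integrable, and $L_n/n\to1$ in $L^1$. In particular $H_n\le\E L_n<\infty$.

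Fix $\eps>0$ and put $y_n=\tilde f_{g_n,q}(y)$, viewed in $Y$. By Lemma~\ref{lem:small} and rotation invariance of $\nu$, we have $y_n\in K_n(\xi)$ with probability tending to $1$.

Let $c_n$ be the image under $\tilde f_{g_n,q}$ of the centre of $S_n$. By stationarity there are $r>0$ and a compact set $C\subset X^\circ$ such that, for each $n$, with probability at least $1-\eps$ we have $d(y_n,c_n)\le r$ and $c_n$ lies over $C$.

A ball of radius $\rho$ in $Y$ has area at most $\pi e^\rho$. So it contains $O(e^\rho)$ points of any $G$-orbit lying over $C$. Consequently, for large $n$, there is a set $\mathcal A_n(q,\xi)$ of at most $e^{3\eps n}$ rectangles such that the event $E_n=\{S_n\notin\mathcal A_n(q,\xi)\}$ has probability at most $2\eps$.

For any probability distribution $\pi$ depending on $(q,S_0,\xi)$ we have $H_n\le\E[-\log\pi(S_n)]$. Take for $\pi$ the average of $\PP(S_n=\cdot\mid q,S_0)$ and the uniform distribution on $\mathcal A_n$. Then
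\[H_n\le\log2+3\eps n+\E[1_{E_n}L_n]\le5\eps n+o(n).\qedhere\]
\end{proof}

\begin{lemma}\label{lem:shift}
For $0\le k\le n$ we have $H(S_n\mid q,S_0,S_k,\xi)=H_{n-k}$.
\end{lemma}

\begin{proof}
Fix $q$. By (M) and Lemma~\ref{lem:integral}, given $S_0$ and $S_k=R$, the pair $(S_n,\xi)$ has the same law as under the normalized area of $R$. Let $H_R(S_n\mid\xi)$ be the conditional entropy for this law. It depends only on the $\widehat G$-orbit of $R$, because $\widehat G$ permutes the rectangles and the coordinates of $\xi$. The probability that $S_k$ belongs to this orbit is the area of $R$. Hence, for fixed $q$, the entropy in question equals
\[\sum_R\operatorname{area}(R)\,H_R(S_n\mid\xi),\]
summed over representatives of the orbits of level $k$. By (S) this is the quantity $H(S_{n-k}\mid S_0,\xi)$ for the differential $g_kq$. Now integrate over $\nu$.
\end{proof}

\begin{proposition}\label{prop:vertical}
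For $\nu$-a.e.\ $q$, every regular point of $\widehat Y$ has a neighbourhood on which each measurable function invariant under the vertical flow is a.e.\ a function of $\xi_q$.
\end{proposition}

\begin{proof}
Fix $k$. By Lemma~\ref{lem:shift}, the conditional mutual information satisfies
\[I(S_k;S_n\mid q,S_0,\xi)=H_n-H_{n-k}.\]
By Lemma~\ref{lem:sublinear} its lower limit as $n\to\infty$ is zero. So for a.e.\ $q$ and all $k$,
\[\inf_{n\ge k}I_q(S_k;S_n\mid S_0,\xi)=0,\]
where $I_q$ is computed with $q$ fixed.

Fix such a $q$ and an invariant function $\phi$, which we may take bounded. By (M), $S_k$ and $\phi$ are independent given $(S_0,\xi,S_n)$. Hence
\[I_q(S_k;\phi\mid S_0,\xi)\le I_q(S_k;S_n\mid S_0,\xi)\qquad\text{for all }n\ge k.\]
Thus $S_k$ and $\phi$ are independent given $(S_0,\xi)$, for every $k$. By (T), $\phi$ is then independent of itself given $(S_0,\xi)$. This means that $\phi$ is a function of $\xi$ on each rectangle of $D_q$. Applying this to the $\widehat G$-translates of $\phi$, we get the same on every rectangle of level $0$. By (S), for a.e.\ $q$ it holds on all rectangles of all levels.

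Let $U$ be a small square with horizontal and vertical sides around a regular point. For large $n$ it misses the preimage of $V_{-n}$, and it meets the preimage of $I_{-n}$ in finitely many horizontal segments. So some horizontal strip of the full width of $U$ lies in a single rectangle of level $-n$. On this strip $\phi$ is a function of $\xi$. Both are constant on vertical segments, so the same relation holds on $U$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:complete} and \ref{thm:main}(ii)}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Case (b) follows from Proposition~\ref{prop:vertical}, rotation invariance of $\nu$ and Fubini's theorem.

In case (a) take for $\nu$ the Haar measure on the orbit of $q$. Then the conclusion of the proposition holds for $Aq$, for a.e.\ $A\in\SL_2(\R)$. Let $\theta$ be the direction that $A$ makes vertical. The map $\tilde f_{A,q}$ takes $\cF_\theta$ to the vertical foliation of $Aq$. The points $z(g_tA)$ run along a geodesic ray ending at $-e^{2i\theta}$. By \eqref{eq:cocycle} and non-tangential convergence, $\xi(\cdot,\theta)=\xi_{Aq}\circ\tilde f_{A,q}$ a.e., for a.e.\ $A$. This gives the claim for a.e.\ $\theta$.
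\end{proof}

For virtually nilpotent groups ergodicity passes from limit points of a Teichm\"uller ray to the ray itself.

\begin{proposition}\label{prop:nil}
Let $G$ be virtually nilpotent. Suppose that $g_{t_j}q\to q_\infty$ in $\cQ$ with $t_j\to\infty$, and that the vertical flow of $q_\infty$ on $\widehat Y$ is ergodic. Then so is the vertical flow of $q$.
\end{proposition}

\begin{proof}
Let $G_0\subset G$ be nilpotent of finite index, and let $\phi$ be a bounded invariant function for $q$. Write $\tilde f_j=\tilde f_{g_{t_j},q}$, also for its lift to the orientation covers, and put $\phi_j=\phi\circ\tilde f_j^{-1}$. Over compact sets of regular points of $q_\infty$ we identify the orientation covers of $g_{t_j}q$ and $q_\infty$ for large $j$.

The flat area measures of $g_{t_j}q$ converge to that of $q_\infty$. Hence for a.e.\ $y$ there are a subsequence and elements $\gamma_j\in G_0$ such that $y_j=\gamma_j^{-1}\tilde f_j(y)$ converges to a regular point of $q_\infty$. Along a further subsequence $\phi_j\circ\gamma_j$ converges weak-$*$. The limit has zero vertical derivative for $q_\infty$, so it is a constant $\kappa$.

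Let $U_j$ be a square of small fixed size centred at $y_j$. The set $\tilde f_j^{-1}(\gamma_jU_j)$ is a flow box centred at $y$ whose width tends to zero. By the Lebesgue differentiation theorem in the horizontal direction, for a.e.\ $y$ the mean of $\phi_j\circ\gamma_j$ over $U_j$ tends to $\phi(y)$. Thus $\phi(y)=\kappa$.

Suppose that $\phi$ is invariant under one term of the upper central series of $G_0$, and let $c$ belong to the next term. Then $\phi_j\circ\gamma_j\circ c=\phi_j\circ c\circ\gamma_j$. So the mean of $\phi_j\circ\gamma_j$ over $cU_j$ tends to $\phi(cy)$, and it also tends to $\kappa$. Hence $\phi\circ c=\phi$ a.e. By induction $\phi$ is $G_0$-invariant.

Now $\phi$ lives on the finite area surface $\widehat Y/G_0$, and all the functions $\phi_j$ have the same mean there. So $\kappa$ equals this mean, whatever $y$ is, and $\phi$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
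If $Y$ is Liouville, then $\xi$ is constant. In cases (a) and (b), Theorem~\ref{thm:complete} says that invariant functions are locally constant on the set of regular points of $\widehat Y$. This set is connected, so $\varphi^\theta$ is ergodic.

In case (c) let $\nu$ be the lift to $\cQ$ of the affine measure on the orbit closure of $q$ in the stratum. By Proposition~\ref{prop:vertical} there is a point of this orbit closure all of whose finitely many lifts to $\cQ$ have ergodic vertical flow. By Chaika and Eskin \cite[Theorem~1.1]{CE}, applied to the orientation cover, for a.e.\ $\theta$ the Teichm\"uller ray of $q$ in direction $\theta$ equidistributes in the orbit closure. So it accumulates at one of these lifts, and Proposition~\ref{prop:nil} applies.
\end{proof}

\subsection{Some comments on Theorem~\ref{thm:main}}
The hypothesis on the exponents cannot be dropped. On a half-translation torus with positive exponent, the leaves on the universal cover are trapped in bands for a.e.\ direction \cite[Section~5]{FS}, although the plane is Liouville.

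Two points remain open. First, Theorem~\ref{thm:complete} is local. We have not shown that two distant ergodic components must have different values of $\xi$. Second, Lemma~\ref{lem:small} holds for every $q$, but Lemma~\ref{lem:shift} needs an invariant measure. For this reason part (ii) leaves out a null set of non-lattice differentials when $G$ is not virtually nilpotent.

\begin{conjecture}
Theorem~\ref{thm:main}(ii) holds for every isotrivial differential and every Liouville regular cover.
\end{conjecture}

\section{Non-ergodicity for covers with bounded harmonic functions}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Since $Y$ is not Liouville, there is a shift-invariant event for Brownian motion whose probability $h(y)$ satisfies $0<h(y)<1$. The function $h$ is harmonic, and $h(W_t)\to0$ with positive probability. We need two properties of $h$.

First, $h$ is non-constant on every orbit $Gw$. Indeed, Brownian motion on $X^\circ$ is recurrent, so $W_t$ comes within distance $1$ of $Gw$ at arbitrarily large times. Harnack's inequality gives $\inf_{Gw}h=0$, while $h(w)>0$.

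Second, the function $\gamma\mapsto\lim_th(\gamma W_t)$ on $G$ is a.s.\ non-constant. The event that it is constant is shift-invariant and $G$-invariant. Its probability therefore descends to a bounded harmonic function on $X^\circ$, which is constant. By L\'evy's zero--one law this constant is $0$ or $1$. If it were $1$, taking expectations would give $h(\gamma y)=h(y)$ for all $\gamma$, contrary to the first property.

Now fix $y$ and use \eqref{eq:limits}. If $\tau(\infty)<\infty$, then $h^*(\gamma y,\Theta)=h(\gamma w)$ with $w=W_{\tau(\infty)}$, and the first property applies. If $\tau(\infty)=\infty$, the second one applies. In both cases $\gamma\mapsto h^*(\gamma y,\Theta)$ is a.s.\ non-constant.

By Fubini's theorem, for a.e.\ $\theta$ the function $h^*(\cdot,\theta)$ is not a.e.\ constant. By Lemma~\ref{lem:integral} it is a first integral of $\cF_\theta$.
\end{proof}

\appendix
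\section{Brownian motion on regular covers}

Here we put the entropy theory of Brownian motion in the form used above. Let $Y$ be a regular $G$-cover of a hyperbolic surface of finite area, and fix $o\in Y$. For a family $\cH$ of bounded harmonic functions write $\xi(W)=(\lim_th(W_t))_{h\in\cH}$.

\begin{lemma}\label{lem:BM}
There is a countable $G$-invariant family $\cH$ with the following property. For every $\eps>0$ and large $n$ there are sets $K_n(\xi)\subset Y$, depending measurably on $\xi$, each a union of at most $e^{\eps n}$ balls of radius $\eps n$, one of them centred at $o$, such that for every starting point
\[\PP\big(W_s\in K_n(\xi(W))\text{ for all }s\le2n\big)\to1 .\]
\end{lemma}

\begin{proof}
The law of $(W_t)_{t\ge1}$ for any starting point is absolutely continuous with respect to that for $o$. So we may assume $W_0=o$.

We use the Lyons--Sullivan discretization \cite{LS,K2,BL}. Take two small concentric discs around $o$, and their $G$-translates. Each time the path enters a small disc and then leaves the large one, a coin is tossed. Its bias is chosen, using Harnack's inequality, so that the chance of success is constant and the exit point is uniform in case of success. The successful exits give stopping times $T_k$ and a random walk $(\gamma_k)$ on $G$ with $d(W_{T_k},\gamma_ko)\le1$. The Poisson boundary of this walk is generated by the limits of bounded harmonic functions along $W$ \cite{K2,BL}. Choose a countable $G$-invariant family $\cH$ whose limits generate it.

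The number of tosses between successes is geometric, and Brownian motion on a surface of finite area is positive recurrent. So the stationary ergodic sequence $T_{k+1}-T_k$ has a finite mean $c>0$, and $T_k/k\to c$ a.s.

Lifting $W$ to the hyperbolic plane, we bound its displacements in successive unit time intervals by independent identically distributed integrable variables. This has two consequences. First, $\E\,d(o,\gamma_1o)<\infty$. Since the orbit $Go$ grows at most exponentially, the walk has finite entropy. Second, almost surely
\begin{equation}\label{eq:speed}
d(W_s,W_{s'})\le C|s-s'|+o(n)\qquad\text{uniformly for }s,s'\le4n.
\end{equation}

For a walk of finite entropy, $H(\gamma_k\mid\xi)=H(\gamma_k)-k\mathfrak h$, where $\mathfrak h=\lim H(\gamma_k)/k$; see \cite{KV,De}. Hence $H(\gamma_k\mid\xi)=o(k)$. For $\delta>0$ put
\[\Gamma_k(\xi)=\{\gamma:\PP(\gamma_k=\gamma\mid\xi)\ge e^{-\delta k}\}.\]
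This set has at most $e^{\delta k}$ elements. By Markov's inequality $\PP(\gamma_k\notin\Gamma_k(\xi))\to0$.

Let $k_j=j\lfloor\delta n\rfloor$ for $1\le j\le3/(c\delta)$. With probability tending to $1$, each $\gamma_{k_j}$ lies in $\Gamma_{k_j}(\xi)$, and every $s\le2n$ is within $2c\delta n$ of some $T_{k_j}$. By \eqref{eq:speed}, $W_s$ is then within $C'\delta n$ of $\gamma_{k_j}o$.

Let $K_n(\xi)$ be the union of the balls of radius $\eps n$ centred at $o$ and at the points of the sets $\Gamma_{k_j}(\xi)o$. There are $O(e^{3\delta n/c})$ of these balls. For $\delta$ small enough the sets $K_n(\xi)$ have all the required properties.
\end{proof}

\end{document}
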